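\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\bT}{\mathbb T}\newcommand{\bG}{\mathbb G}
\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}\newcommand{\fp}{\mathfrak p}
\newcommand{\fc}{\mathfrak c}\newcommand{\fD}{\mathfrak D}
\newcommand{\ii}{\mathfrak i}\newcommand{\jj}{\mathfrak j}
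\newcommand{\hG}{\widehat G}\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Ann}{Ann}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Spm}{Spm}
\DeclareMathOperator{\GK}{GKdim}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\SO}{SO}

\title{Fontaine operators and Langlands duality for primitive ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A primitive ideal in the enveloping algebra of a semisimple group determines a special nilpotent orbit of an endoscopic subgroup of the dual group. We show that if the ideal kills a non-zero locally analytic Hecke eigenvector, then Fontaine's nilpotent operator of the associated Galois representation lies in the closure of this orbit. There is no finite slope or genericity assumption. The result holds for all root systems, apart from integral infinitesimal characters in type $E_8$ and one cell in type $F_4$. We apply it to $p$-adic automorphic forms on definite symplectic and odd orthogonal groups.
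\end{abstract}

\tableofcontents

\section{Introduction}

Fix a prime $p$. In the $p$-adic Langlands program, a Hecke eigenspace of $p$-adic automorphic forms is expected to reflect the $p$-adic Hodge theory of its Galois representation. This paper concerns the part of this expectation that only involves the Lie algebra $\fg$. By Fontaine (\cite{Fo}), the $B_{\rm dR}$-representation attached to a $p$-adic Galois representation is classified by the Sen weights modulo $\Z$ together with a nilpotent operator $\nu$. Dospinescu, Pa\v sk\=unas and Schraen proved that the Sen weights give the action of the centre of $U(\fg)$ (\cite{DPS}). This leaves the problem of relating $\nu$ to the rest of $U(\fg)$. We show that the two-sided ideals of $U(\fg)$ bound $\nu$, through the Langlands duality between cells and special nilpotent orbits.

We begin with the global setting (see \S~\ref{secglobal}). Let $F$ be a totally real field and $\mathcal G/F$ a form of $\Sp_{2n}$ or $\SO_{2n+1}$ which is compact at the infinite places and split at the finite places. Let $E/\Q_p$ be a large finite extension and put $\fg:=\Lie\mathcal G(F\otimes_\Q\Q_p)\otimes_{\Q_p}E$. Assume $p>2$. Let $\Pi$ be the Banach space of $p$-adic automorphic forms on $\mathcal G$ of some tame level, localized at a maximal ideal whose residual Galois representation is absolutely irreducible, and let $\bT$ be its Hecke algebra. A point $x:\bT[1/p]\to E$, with kernel $\fm_x$, has a Galois representation $r_x$ and a locally analytic eigenspace $\Pi^{\an}[\fm_x]$. The Sen operators and the Fontaine operators of $r_x$ at the various embeddings $F\hookrightarrow E$ give two elements $\Theta_x$ and $\nu_x$ of the Langlands dual Lie algebra $\hg$.

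Let $I\subset U(\fg)$ be a primitive ideal. Its infinitesimal character is represented by a semisimple element $\kappa\in\hg$. The eigenspaces of $\ad\kappa$ with eigenvalue in $\Z$ span a reductive subalgebra $\fh\subseteq\hg$. The ideal $I$ determines a two-sided cell in the Weyl group of $\fh$, hence a special nilpotent orbit $O(I)\subset\fh$ (see \S~\ref{seccells}).

\begin{theorem}[cf.\ \S~\ref{secglobal}]\label{intA}
If $\mathcal G$ is orthogonal, assume that $\kappa-\rho$ is an algebraic character, where $\rho$ is half the sum of the positive roots. If $I$ kills a non-zero vector of $\Pi^{\an}[\fm_x]$, then the semisimple part of $\Theta_x$ is conjugate to $\kappa$, and
\[\nu_x\in\overline{O(I)}.\]
\end{theorem}

Here are two examples, for one factor $\mathfrak{sp}_{2n}$ of $\fg$. If $\kappa$ is integral and the associated variety of $I$ is the closure of the orbit $(2,2,1^{2n-4})$, then $\nu_x\in\mathfrak{so}_{2n+1}$ has Jordan type at most $(3,1^{2n-2})$. If $I$ is the annihilator of the Weil representation, then $\kappa=(n-\frac12,\dots,\frac12)$, $\fh=\mathfrak{so}_{2n}$ and $\nu_x=0$.

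The proof only uses a few formal properties of $\Pi$, listed in Hypothesis \ref{hyp}. They make sense for any semisimple group $G$ over $\Q_p$, and we work in this generality.

\begin{theorem}[cf.\ Theorem \ref{main}]\label{intB}
Assume Hypothesis \ref{hyp}, and that $G$ is simply connected or $\kappa-\rho$ is an algebraic character. Then the conclusion of Theorem \ref{intA} holds provided that
\begin{itemize}
\item[$(*)$] $\fh$ has no factor of type $E_8$, and the component of $O(I)$ in a factor of type $F_4$ is never $\widetilde A_1$.
\end{itemize}
It also holds, in all types, if $O(I)$ is a Richardson orbit or is induced from the minimal orbit of a simply laced factor of a Levi subalgebra.
\end{theorem}

Condition $(*)$ is automatic when $\fg$ is simple and $\kappa$ is not integral. We do not know whether it can be removed, and we make no claim about the converse implication. One consequence is that the failure of the adjoint representation to be de Rham forces eigenvectors to generate large $\fg$-modules.

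\begin{corollary}[cf.\ Corollary \ref{growth}]
Let $\mathcal G$ be symplectic and let $0\neq v\in\Pi^{\an}[\fm_x]$ be finite under the centre of $U(\fg)$. Then
\[2\,\GK U(\fg)v\ \geq\ \dim\fg-\sum_{w|p}\dim_E D_{\rm dR}\big(\mathfrak{so}_{2n+1}(r_x)|_{\Gal_{F_w}}\big).\]
\end{corollary}

For modular curves, Pan described the Fontaine operator geometrically (\cite{Pan2}); see \cite{Ji1}, \cite{Ji2} for recent work of Jiang in this direction. For $\GL_n$, at generic trianguline points and under Taylor--Wiles hypotheses, the relation between $\nu$ and highest weight modules comes from the local model of Breuil, Hellmann and Schraen (\cite{BHS}). In that setting Wu proved that partially classical points are partially de Rham (\cite{Wu}), and Hellmann, Hernandez and Schraen related the patching functor to Bezrukavnikov's functor (\cite{HHS}). These finite slope results are the closest to ours. We use neither triangulations nor Shimura varieties. Outside type $A$ one also meets difficulties with no analogue for $\GL_n$: $\fh$ need not be a Levi subalgebra, and a special orbit need not be Richardson.

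We now outline the proof. Write $I=\Ann L(\zeta_0)$ for a simple highest weight module $L(\zeta_0)$. Letting the Hecke algebra act on matrix coefficients of the universal Verma module, we obtain functionals $\varphi$ on the Hecke algebra with values in analytic functions on weight space (\S~\ref{secfun}). They detect the point $x$. Moreover, for each positive root $\alpha$ with $\langle\zeta_0,\alpha^\vee\rangle\in\Z_{>0}$, a Hecke operator which vanishes at the classical points lying over the corresponding hyperplane is sent to a function vanishing on this hyperplane. As in \cite{DPS}, this rests on a density statement for locally algebraic vectors.

On the Galois side, the Fontaine operator of the family defines a map from a formal neighbourhood of $x$ to $Y=\fh\times_{\ft^*/W_\kappa}\ft^*$, where $\ft^*$ is a Cartan subalgebra of $\fh$ and $W_\kappa$ its Weyl group. The above property says that $\varphi$ extends to certain functions on $Y$ with simple poles along root hyperplanes. The main observation is that this information in codimension one suffices. A covariant of degree $k$ with values in a small representation is a combination of such functions, with coefficients vanishing to order $k$ at the origin of $\ft^*$ (\S~\ref{seccov}). The cases $k=1,2$, applied to Levi subalgebras, give the last assertion of Theorem \ref{intB}. Under $(*)$, the closure of a special orbit is an intersection of orbit closures of these two kinds (\S~\ref{apporb}).

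\section{Preliminaries}

\subsection{General notation}

We enlarge the finite extension $E/\Q_p$ whenever convenient. Let $G$ be a connected semisimple group over $\Q_p$, split over $E$. Put $\fg:=\Lie G_E$ and $U:=U(\fg)$. Fix a split maximal torus $T\subset G_E$ of dimension $l$, with Lie algebra $\ft$, roots $\Phi\supset\Phi^+$ and Weyl group $W$. Let $\hG$ be the split adjoint group with root system $\Phi^\vee$. Its maximal torus $\widehat T$ has Lie algebra $\ft^*$. We index the roots of subgroups of $\hG$ by the corresponding elements of $\Phi$.

For $\zeta\in\ft^*$, $M(\zeta)$ and $L(\zeta)$ denote the Verma module and the simple module of highest weight $\zeta-\rho$. We call $\zeta$ \emph{algebraic} if $\zeta-\rho$ is a dominant element of $X^*(T)$.

We fix $\kappa\in\ft^*$. Let $\Phi_\kappa:=\{\alpha\in\Phi\mid\langle\kappa,\alpha^\vee\rangle\in\Z\}$, with Weyl group $W_\kappa$. We assume, as we may, that $\langle\kappa,\alpha^\vee\rangle\geq0$ for $\alpha\in\Phi_\kappa^+:=\Phi_\kappa\cap\Phi^+$. Let $H\subseteq\hG$ be the connected reductive subgroup containing $\widehat T$ with roots $\Phi_\kappa$, and $\fh:=\Lie H$. Put $Y:=Y_H:=\fh\times_{\ft^*/W_\kappa}\ft^*$.

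\subsection{Fontaine operators}\label{secconn}

We recall the normal form of a connection with a simple pole, in families.

Let $B$ be an $E$-algebra. A \emph{$\hG$-connection} $D$ over $B$ is an exact tensor functor $V\mapsto D(V)$ from representations of $\hG$ to finite projective $B[[t]]$-modules with a $B$-linear operator $\nabla$ satisfying the Leibniz rule for $t\frac d{dt}$. Its \emph{Sen operator} $\Theta$ is $\nabla$ modulo $t$.

Let $L'\subset E$ be a finite extension of $\Q_p$ and $B$ an affinoid algebra. A continuous representation of $\Gal_{L'}$ over $B$ has a module $D^+_{\rm dif}$, compatible with tensor products and base change (\cite{Fo}, \cite{BC}, \cite{Bel}). It is defined over $B\otimes_{\Q_p}L'(\mu_{p^n})$ for large $n$. Extending $L'\subset E$ to $L'(\mu_{p^n})$, we get a connection over $B$. For a representation over a field which is de Rham with Hodge--Tate cocharacter $\zeta$ at the embedding $L'\subset E$, this connection is $t\frac d{dt}+\zeta$.

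\begin{lemma}\label{normal}
Let $B$ be a complete noetherian local $E$-algebra with residue field $E$, let $\zeta_0\in W_\kappa\kappa$ and $h\in\ft^*\otimes\fm_B$. Let $D$ be a $\hG$-connection over $B$ such that $\Theta$ and $\zeta_0+h$ have the same image in $(\ft^*/W)(B)$. Write $\hg(j)$ for the $j$-eigenspace of $\ad\zeta_0$. Then, after enlarging $E$,
\[D\cong t\tfrac d{dt}+\zeta_0+\sum_{k\geq0}X_kt^k,\qquad X_k\in\hg(-k)\otimes B,\]
and $X:=\sum_kX_k$ satisfies $(X,h)\in Y(B)$.
\end{lemma}
\begin{proof}
After enlarging $E$ the underlying torsor is trivial, and we may assume that $\Theta$ modulo $\fm_B$ has semisimple part $\zeta_0$. The conjugation map $\hG\times\hg(0)\to\hg$ is smooth at this point, so we may assume $\Theta=\zeta_0+X_0$ with $X_0\in\hg(0)\otimes B$. Let $W_0$ be the stabilizer of $\zeta_0$. As $\ft^*/W_0\to\ft^*/W$ is \'etale at $\zeta_0$, the elements $X_0$ and $h$ have the same image in $\ft^*/W_0$.

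For $k\geq1$, the gauge transformation $\exp(t^kZ)$ changes the coefficient of $t^k$ by $\pm(k+\ad\Theta)Z$ and leaves the earlier ones unchanged. The operator $k+\ad\Theta$ is invertible on $\hg(j)\otimes B$ for $j\neq-k$. This gives the normal form by induction on $k$. Finally $X$ lies in the parabolic subalgebra $\oplus_{k\geq0}\hg(-k)$ of $\fh$, with Levi component $X_0$, so it has the same invariants as $X_0$.
\end{proof}

For $B=E$, the nilpotent element $\nu:=X\in\fh$ is the \emph{Fontaine operator} of $D$. Its geometric $H$-orbit only depends on $D$ and $\kappa$. Indeed, changing $\zeta_0$ amounts to conjugating by $N_H(\widehat T)$. An isomorphism $g(t)$ between two normal forms is polynomial in $t$ with values in $H$, and $g(1)$ conjugates one operator to the other (see \cite{BaVa}).

\subsection{Primitive ideals and special orbits}\label{seccells}

We collect the facts on cells that we need.

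Let $\leq_L$, $\leq_R$, $\leq_{LR}$ be the Kazhdan--Lusztig preorders on $W_\kappa$, normalized so that $1$ is the largest element. Let $W^\kappa$ be the set of $w\in W_\kappa$ which are longest in $w\,{\rm Stab}_W(\kappa)$, and put $I_w:=\Ann L(w\kappa)$. Let $O(w)\subset\fh$ be the dense orbit in the associated variety of the annihilator of the simple \emph{$\fh$-module} of highest weight $w\cdot0$. For a standard Levi subgroup $L\subseteq H$, write $w=w_Ld$ with $w_L\in W_L$ and $d$ minimal in $W_Ld$.

\begin{itemize}
\item[(C1)] Over $\overline E$, every primitive ideal with infinitesimal character $\kappa$ is $I_w$ for some $w\in W^\kappa$, and $\Ann L(\kappa)$ is the only maximal one. If $w\in W^\kappa$ and $z\leq_Lw$, then $z\in W^\kappa$ and $I_z\subseteq I_w$ (Duflo, Joseph, Vogan and the Kazhdan--Lusztig conjecture, see \cite[Kap.~5, 7, 16]{Ja}).
\item[(C2)] The $O(w)$ are the special orbits, and $y\leq_{LR}w$ if and only if $O(w)\subseteq\overline{O(y)}$ (\cite[\S~3]{BV}, \cite{Ge2}).
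\item[(C3)] If $y\leq_Rz$ then $y_L\leq_Rz_L$ in $W_L$ (\cite{Ge1}). If $u\sim_Lu'$ in $W_L$ and $d$ is minimal in $W_Ld$, then $ud\sim_Lu'd$ (\cite[9.11]{Lu2}). If $d$ is the longest such element, the simple module attached to $ud$ is parabolically induced, so $O(ud)=\Ind_L^HO(u)$ (\cite{BV0}).
\item[(C4)] The simple reflections of an irreducible Weyl group lie in one two-sided cell, and each left cell in it contains a simple reflection (\cite[\S~3]{Lu1}). In the simply laced case the corresponding orbit is the minimal one.
\end{itemize}

We put $O(I_w):=O(w)$ for $w\in W^\kappa$. This only depends on $I_w$, and (\cite{Ja}, \cite{BV0})
\begin{equation}\label{gk}
\GK U/I_w=|\Phi|-|\Phi_\kappa|+\dim O(w).
\end{equation}
For $z\in W^\kappa$ put
\[S(z):=\{\alpha\in\Phi_\kappa^+\mid\langle z\kappa,\alpha^\vee\rangle>0\}=\{\alpha\in\Phi^+_\kappa\mid z^{-1}\alpha>0\}.\]
The number of positive roots of $L$ outside $S(z)$ is the length of $z_L$.

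\begin{definition}
A nilpotent orbit of $\fh$ is \emph{elementary} if it is $\Ind_L^HO_L$, where $L$ is a standard Levi subgroup and $O_L$ is either zero or the minimal orbit of one simply laced simple factor of $\fl:=\Lie L$. In the second case we call this factor the \emph{marked factor}.
\end{definition}

\begin{lemma}\label{cell}
Let $w\in W^\kappa$ and assume that $O(w)$ lies in the closure of the elementary orbit $\Ind_L^HO_L$. Then there is $z\in W^\kappa$ with $I_z\subseteq I_w$ such that $S(z)$ contains all positive roots of $L$, except at most one root of the marked factor.
\end{lemma}
\begin{proof}
Let $u=1$ if $O_L=0$, and let $u$ be a simple reflection of the marked factor otherwise. Let $y=ud$ with $d$ the longest minimal coset representative. Then $y\leq_{LR}w$ by (C2)--(C4). By positivity of the structure constants of the Kazhdan--Lusztig basis, $C_y$ occurs in some $C_aC_wC_b$. So there is $z$ with $y\leq_Rz\leq_Lw$. By (C3) we have $u\leq_Rz_L$. By (C2) for $L$, either $z_L=1$ or $z_L\sim_{LR}u\neq1$. In the second case (C3) and (C4) allow us to move $z$ in its left cell so that $z_L$ is a simple reflection of the marked factor. We conclude by (C1).
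\end{proof}

\section{Functionals on the Hecke algebra}\label{secfun}

In this section we construct the functionals $\varphi$ of the introduction.

\subsection{Notation and setup}

Write $\fg=\oplus_\tau\fg_\tau$ as a sum of simple factors, and $\hG=\prod_\tau\hG_\tau$ accordingly.

\begin{hypothesis}\label{hyp}
We are given
\begin{itemize}
\item[(1)] a uniform open subgroup $K\subset G(\Q_p)$ and a Banach representation $\Pi$ of $K$ with unit ball $\Pi^0\cong\cC(K,\cO_E)^{\oplus e}$, where $K$ acts by right translation;
\item[(2)] a complete noetherian local $\cO_E$-algebra $\bT$ with finite residue field, acting on $\Pi^0$ and commuting with $K$;
\item[(3)] for each $\tau$, a finite extension $L_\tau\subset E$ of $\Q_p$ and a continuous morphism $r_\tau:\Gal_{L_\tau}\to\hG_\tau(\bT[1/p])$.
\end{itemize}
We assume that for $\zeta$ algebraic and $K'\subset K$ open, $\bT[1/p]$ acts semisimply on $\Hom_{K'}(L(\zeta),\Pi)$. We also assume that at each point $y$ of its support, $r_{\tau,y}$ is de Rham with Hodge--Tate cocharacter $\zeta_\tau$ at $L_\tau\subset E$, for all $\tau$. We call such a point $y$ \emph{classical of weight $\zeta$}.
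\end{hypothesis}

From now on we assume this hypothesis, and that $G$ is simply connected or $\kappa-\rho\in X^*(T)$. We fix $z\in W^\kappa$ and put $\zeta_0:=z\kappa$ and $S:=S(z)$. We also fix a point $x:\bT[1/p]\to E$ and a vector
\[0\neq v\in\Pi^{\an}[\fm_x]\quad\text{such that}\quad(\Ann L(\zeta_0))\,v=0.\]

Equip $\fg$ with the norm defined by the lattice $\log K$. Put $K_m:=K^{p^m}$, and let $\Pi_m\subset\Pi^{\an}$ be the Banach space of vectors which are rigid analytic on each coset of $K_m$. Using coset representatives and $\exp$, we identify $\Pi_m$ with a finite direct sum of copies of $\cO(\mathbb B(p^{-m}))$, where $\mathbb B(R)\subset\fg$ is the closed ball of radius $R$. The following lemma is well known (compare \cite{Pan1}).

\begin{lemma}\label{aff}
The action of $\bT$ on $\Pi_m$ extends to a continuous action of the ring of functions on an affinoid subdomain of $({\rm Spf}\,\bT)^{\rm rig}$.
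\end{lemma}
\begin{proof}
The ring $\bT$ acts through $M_e(\cO_E[[K]])$, by left translations. For $m'$ large, left translation by $K_{m'}$ is trivial modulo $p$ on the unit ball of $\Pi_m$. Some power $\fm_\bT^k$ maps to zero in the finite ring $M_e((\cO_E/p)[K/K_{m'}])$. Hence the $p$-adic completion of $\bT[\fm_\bT^k/p]$ acts on this unit ball.
\end{proof}

Let $\fD:=\{\zeta\mid|\langle\zeta,\alpha^\vee\rangle|\leq p^c\ \text{for all }\alpha\in\Phi\}$, with $c\in\Z_{\geq0}$ so large that $\zeta_0\in\fD$. This is a $W$-stable closed polydisc containing all algebraic weights.

A \emph{matrix coefficient} of a highest weight module $N$ is a power series
\[Z\longmapsto\sum_{d\geq0}\ell(Z^dn)/d!\]
on $\fg$, with $n\in N$ and $\ell$ in the restricted dual of $N$. In the universal Verma module over $\cO(\fD)$, the $\cO(\fD)^0$-span of the PBW monomials in the $p^cf_\alpha$ is stable under $p^c$ times a Chevalley lattice. So there is $m_0$ such that all matrix coefficients of this module converge on $\fD\times\mathbb B(p^{-m_0})$. Enlarging $m_0$, we assume $v\in\Pi_{m_0}$.

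Fix $m$ such that $p^{m-m_0}$ exceeds the constant $C$ of Proposition \ref{closure}. Let $\Pi'\subset\Pi_m$ be the subspace of vectors whose components converge on $\mathbb B(p^{-m_0})$; it contains $v$. Let $A$ be the affinoid algebra of Lemma \ref{aff}, and put $\cA:=A\widehat\otimes_E\cO(\fD)$. Then $x\in\Spm A$, and the $r_\tau$ define a $\hG$-connection $D$ over $A$. Its fibre at $x$ defines $\Theta_x$ and $\nu_x$.

A \emph{classical pair} is an $\overline E$-point $(y,\zeta)$ of $\Spm\cA$ such that $y$ is classical of a weight in $W\zeta$. Let $J\subset\cA$ be the ideal of functions vanishing at all classical pairs.

\subsection{Approximation by locally algebraic vectors}

We show that relations which hold at classical pairs also hold on vectors killed by suitable ideals.

Let $\fD'$ be either $\fD$, or a hyperplane $\{\zeta\in\fD\mid\langle\zeta,\beta^\vee\rangle=k\}$ which meets $\rho+X^*(T)$, where $\beta$ is a simple root of $\Phi$ and $k\in\Z_{>0}$. For $\zeta\in\fD'$, put $N(\zeta):=M(\zeta)$ in the first case and $N(\zeta):=M(\zeta)/M(s_\beta\zeta)$ in the second.

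\begin{proposition}\label{approx}
Let $a\in\cA$ vanish at all classical pairs $(y,\zeta)$ with $\zeta\in\fD'$. Then for every $\zeta\in\fD'(E)$, the operator $a(\zeta)\in A$ kills every vector of $\Pi'$ which is killed by $\Ann N(\zeta)$.
\end{proposition}
\begin{proof}
The modules $N(\zeta)$ have a PBW basis independent of $\zeta$. Fix a basis vector $n$, a dual basis vector $\ell$, and one of the summands $\cO(\mathbb B(p^{-m}))$ of $\Pi_m$. Placing the matrix coefficient of $(n,\ell)$ in this summand gives an analytic map $c:\fD'\to\Pi_m$.

Suppose $\zeta\in\fD'$ is algebraic and $\langle\zeta,\gamma^\vee\rangle$ is large for all simple $\gamma$ (other than $\beta$ in the second case). The kernel of $N(\zeta)\to L(\zeta)$ is generated by the vectors $f_\gamma^{\langle\zeta,\gamma^\vee\rangle}\otimes1$, so $\ell$ vanishes on it. Thus $c(\zeta)$ is $L(\zeta)$-isotypic under $K_m$, and $a(\zeta)c(\zeta)=0$ by the semisimplicity in Hypothesis \ref{hyp}. These $\zeta$ are Zariski-dense in $\fD'$, so $a(\zeta)c(\zeta)=0$ for all $\zeta\in\fD'$. By Proposition \ref{closure}, a vector of $\Pi'$ killed by $\Ann N(\zeta)$ lies in the closed span of the $c(\zeta)$.
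\end{proof}

\subsection{Vanishing along root hyperplanes}

We define the functionals and prove their three properties.

Let $v_\zeta\in M(\zeta)$ be the highest weight vector and $v^*_\zeta$ the dual vector. For $u_1,u_2\in U$, consider
\[c(\zeta):\ Z\longmapsto\sum_{d\geq0}v_\zeta^*(u_1Z^du_2v_\zeta)/d!,\]
placed in one summand of $\Pi_m$. For fixed $\zeta$, these series span the matrix coefficients of the \emph{simple} module $L(\zeta)$. For a continuous linear form $u$ on $\Pi_m$, define the continuous $\cO(\fD)$-linear map
\[\varphi:\cA\longrightarrow\cO(\fD),\qquad\varphi(a)(\zeta):=u\big(a(\zeta)c(\zeta)\big).\]
Let $\cF$ be the set of all these maps. It is stable under precomposition with multiplication by elements of $A$.

Put $h:=\zeta-\zeta_0$ and $h_\alpha:=\langle h,\alpha^\vee\rangle\in\cO(\fD)$. For $\alpha\in S$, let $J'_\alpha\subset\cA$ be the ideal of functions vanishing at the classical pairs with $h_\alpha=0$, and put
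\[J_\alpha:=\{a\in\cA\mid ba\in J'_\alpha\text{ for some }b\in\cO(\fD)\setminus(h_\alpha)\}.\]
Then $\cA/J_\alpha$ is reduced and torsion-free over $\cO(\fD)/h_\alpha$. Its spectrum is a union of irreducible components of $\Spm\cA/J'_\alpha$, so classical pairs are Zariski-dense in it.

\begin{proposition}\label{three}
(1) We have $\varphi(J)=0$ for all $\varphi\in\cF$.

(2) We have $\varphi(J_\alpha)\subseteq(h_\alpha)$ for all $\varphi\in\cF$ and $\alpha\in S$.

(3) If $\varphi(a)(\zeta_0)=0$ for all $\varphi\in\cF$, then $a(x,\zeta_0)=0$.
\end{proposition}
\begin{proof}
(1) follows from Proposition \ref{approx} for $\fD'=\fD$, since $\Ann M(\zeta)$ kills $c(\zeta)$.

(2) As $(h_\alpha)$ is prime, it is enough to treat $a\in J'_\alpha$. Choose $w\in W$ such that $\beta:=w\alpha$ is simple in $\Phi$, and let $\fD'$ be the image of $\{h_\alpha=0\}$ under $w$. It has equation $\langle\zeta,\beta^\vee\rangle=\langle\zeta_0,\alpha^\vee\rangle\in\Z_{>0}$, and it meets $\rho+X^*(T)$ by our assumption on $(G,\kappa)$. The set of classical pairs is $W$-stable. So by Proposition \ref{approx}, whenever $\zeta\in\fD(E)$ and $h_\alpha(\zeta)=0$, the operator $a(\zeta)$ kills the vectors of $\Pi'$ killed by $\Ann N(w\zeta)$.

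Suppose moreover that $\pm\alpha$ are the only integral roots of $\zeta$. Then $\zeta$ is dominant, so $\Ann L(\zeta)$ is the only maximal ideal with its infinitesimal character, by (C1). It therefore contains $\Ann N(w\zeta)$, and $\varphi(a)(\zeta)=0$. We have only removed countably many hyperplanes from $\{h_\alpha=0\}(E)$, so these $\zeta$ are Zariski-dense by Baire's theorem.

(3) The assumption says that $a(\zeta_0)$ kills all the $c(\zeta_0)$. By Proposition \ref{closure}, $v$ is in their closed span. Hence $a(x,\zeta_0)v=a(\zeta_0)v=0$.
\end{proof}

\section{Covariants with simple poles}\label{seccov}

In this section we prove an inclusion of ideals on the variety $Y$.

We write $(X,h)$ for a point of $Y$, and again $h_\alpha:=\langle h,\alpha^\vee\rangle$. The variety $Y$ is normal: it is a complete intersection which, by Kostant's theorem, is smooth where $X$ is regular. For $\alpha\in\Phi^+_\kappa$, let $Z_\alpha\subset Y$ be the reduced closure of
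\[\{(\Ad(g)h,h)\mid g\in H,\ h_\alpha=0\},\]
and let $\ii_\alpha$ be its ideal. For a Levi subgroup $L\supseteq\widehat T$, let $\delta_L$ be the product of the $h_\alpha$ over the $\alpha\in\Phi^+_\kappa$ which are not roots of $L$. The Jordan decomposition gives an isomorphism
\begin{equation}\label{slice}
H\times^LY_L[\delta_L^{-1}]\xrightarrow{\ \sim\ }Y[\delta_L^{-1}],
\end{equation}
compatible with the subvarieties $Z_\alpha$ for the roots $\alpha$ of $L$.

A representation of $H$ is \emph{small} if twice a root is never one of its weights. The reduction to rank one in the next proof is the one behind Broer's restriction theorem for small representations (\cite{Br}).

\begin{lemma}\label{small}
Let $V$ be a small representation of $H$, and $f:\fh\to V$ an $H$-equivariant polynomial map which is homogeneous of degree $k$. Let $\Delta:=\prod_{\alpha\in\Phi^+_\kappa}h_\alpha$ and let $\fp\subset E[\ft^*]$ be the ideal of the origin. Then the components of $\Delta f(X)$ lie in $\fp^k\cdot\bigcap_\alpha\ii_\alpha$.
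\end{lemma}
\begin{proof}
For $c\in V^{\widehat T}$, define $F_c:Y[\Delta^{-1}]\to V$ by $F_c(\Ad(g)h,h):=gc$. Let $(c_j)$ be a basis of $V^{\widehat T}$ and write $f|_{\ft^*}=\sum_jf_jc_j$, with $f_j\in\fp^k$. Then $f(X)=\sum_jf_j(h)F_{c_j}$. So it suffices to show that $\Delta F_c$ is regular on $Y$ and vanishes on each $Z_\alpha$.

Let $L$ be the Levi subgroup with roots $\pm\alpha$. As $V$ is small, $c=c_0+\iota(\alpha)$, where $c_0$ is $L$-invariant, $\iota:[\fl,\fl]\to V$ is linear and $L$-equivariant, and $\alpha\in\ft^*$ is the coroot of $[\fl,\fl]\cong\mathfrak{sl}_2$. Let $X'$ be the component of $X\in\fl$ in $[\fl,\fl]$. On $Y_L$ we then have
\[h_\alpha F_c=h_\alpha c_0+2\iota(X').\]
This is regular, and it vanishes where $X'=0$ and $h_\alpha=0$. By \eqref{slice}, $\Delta F_c$ is regular on $Y[\delta_L^{-1}]$ and vanishes on the dense open subset $Z_\alpha[\delta_L^{-1}]$ of $Z_\alpha$. As $\alpha$ varies, the open sets $Y[\delta_L^{-1}]$ cover $Y$ up to codimension two. We conclude by normality.
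\end{proof}

Now fix an elementary orbit $\Ind_L^HO_L$. Put $\delta:=\delta_L$, and let $\fp_L\subset E[\ft^*]$ be the ideal of the centre $\mathfrak z$ of $\fl$. Let $\fl_i$ be the simple factors of $\fl$, with positive roots $\Phi^+_i$, and put $\Delta_i:=\prod_{\alpha\in\Phi_i^+}h_\alpha$. We define a covariant $f_i$ of $\fl_i$, of degree $k_i$, as follows.
\begin{itemize}
\item If $\fl_i$ is not marked, $k_i=1$ and $f_i$ is the identity. The adjoint representation is small.
\item If $\fl_i$ is marked, $k_i=2$ and $f_i(X)$ is the image of $X^2$ in the quotient of ${\rm Sym}^2\fl_i$ by its Cartan component. This quotient is small, because twice a root has multiplicity one in ${\rm Sym}^2\fl_i$ and all roots are conjugate. By Kostant's theorem on highest weight orbits (\cite{Li}), the zero set of $f_i$ is the closure of the minimal orbit.
\end{itemize}
The components of $f_i$ generate an $L$-stable ideal on $Y_L$, hence by \eqref{slice} an ideal of $\cO(Y)[\delta^{-1}]$. Let $\jj_i$ be its intersection with $\cO(Y)$, and put
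\[\jj:=\Big\{a\in\cO(Y)\ \Big|\ \delta^Na\in\fp_L\cO(Y)+\sum_i\jj_i\text{ for some }N\Big\}.\]

\begin{proposition}\label{ideals}
(1) For $N$ large, $\delta^N\Delta_i\,\jj_i\subseteq\fp_L^{k_i}\cdot\bigcap_{\alpha\in\Phi^+_i}\ii_\alpha$.

(2) If $(X,0)$ lies in the zero set of $\jj$, then $X\in\overline{\Ind_L^HO_L}$.
\end{proposition}
\begin{proof}
(1) Both sides are $H$-stable. After inverting $\delta$, the inclusion can be checked on $Y_L$ by \eqref{slice}. There it is Lemma \ref{small} for the factor $\fl_i$.

(2) The zero set of $\jj$ is the closure of the set of $(\Ad(g)(h+n),h)$ with $g\in H$, $h\in\mathfrak z$, $\delta(h)\neq0$ and $n\in\overline{O_L}$. Let $P$ be a parabolic subgroup with Levi factor $L$, and $\mathfrak n_P$ the nilradical of its Lie algebra. This set is contained in the image of the proper map $H\times^P(\mathfrak z+\overline{O_L}+\mathfrak n_P)\to Y$. The fibre of this image over $h=0$ is $H\cdot(\overline{O_L}+\mathfrak n_P)=\overline{\Ind_L^HO_L}$.
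\end{proof}

\section{The bound on the Fontaine operator}

In this section we combine the two previous ones. We keep the setting of \S~\ref{secfun}.

\subsection{The local model}

We map a formal neighbourhood of $(x,\zeta_0)$ to $Y$ and locate the images of the hyperplane families.

By Proposition \ref{three} (1) and (3), $(x,\zeta_0)$ is a point of $\Spm\cA/J$. Let $B$ be the completed local ring of $\cA/J$ at this point. The Sen operator of $D$ and $\zeta=\zeta_0+h$ have the same image in $\ft^*/W$ at all classical pairs, hence over $\cA/J$. In particular,
\begin{equation}\label{sen}
\text{the semisimple part of $\Theta_x$ is conjugate to $\kappa$.}
\end{equation}
Lemma \ref{normal} gives a point $(X,h)\in Y(B)$, that is a morphism $\cO(Y)\to B$, whose reduction modulo $\fm_B$ is $(\nu_x,0)$.

\begin{lemma}\label{ss}
For $\alpha\in S$ we have $\ii_\alpha B\subseteq J_\alpha B$.
\end{lemma}
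\begin{proof}
Put $k:=\langle\zeta_0,\alpha^\vee\rangle>0$ and $Q:=t^{-k}D(\hg)/t^{k+1}D(\hg)$. At a classical pair with $h_\alpha=0$, the module $D(\hg)$ has a basis of eigenvectors of $\nabla$. Among their eigenvalues are $0$ ($l$ times), $k$ and $-k$. So the kernel of $\nabla$ on the fibre of $Q$ has dimension at least $l+2$. This is a condition on minors, so it holds over every field to which $\cA/J_\alpha$ maps.

The ring $B/J_\alpha B$ is reduced, as affinoid algebras are excellent, and it is flat over $\cA/J_\alpha$. Let $\Bbbk$ be its residue field at a minimal prime. It is enough to show $(X,h)\in Z_\alpha(\Bbbk)$. By flatness $\cO(\fD)/h_\alpha$ embeds in $\Bbbk$. So for $\beta\in\Phi\setminus\{\pm\alpha\}$, the element $h_\beta\in\Bbbk$ is transcendental over $E$.

We now work over $\Bbbk$. The eigenvalues of $\nabla$ on $t^jD(\hg)/t^{j+1}D(\hg)$ are $j$ ($l$ times) and the $j+\langle\zeta_0,\beta^\vee\rangle+h_\beta$ for $\beta\in\Phi$. Hence the generalized kernel of $\nabla$ on $Q$ has dimension $l+2$, and so it equals the kernel. Also, these eigenvalues are non-zero for $|j|>k$. So the generalized kernel of $\nabla$ on $D(\hg)[1/t]$ lies in $t^{-k}D(\hg)$ and embeds in $Q$. It is therefore killed by $\nabla$.

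In the normal form of Lemma \ref{normal}, the injection $\fh\otimes\Bbbk\to D(\hg)[1/t]$ which sends $Z\in\hg(j)$ to $t^{-j}Z$ intertwines $\ad X$ and $\nabla$. Thus $\ad X$ kills its generalized kernel, and $X$ is semisimple. Then $X$ is conjugate to $h$ over $\overline\Bbbk$, so $(X,h)\in Z_\alpha(\Bbbk)$.
\end{proof}

\subsection{Proof of the main theorem}

We first treat elementary orbits.

\begin{proposition}\label{elem}
Let $\Ind_L^HO_L$ be elementary. Assume that $S$ contains all positive roots of $L$, except at most one root of the marked factor. Then $\nu_x\in\overline{\Ind_L^HO_L}$.
\end{proposition}
\begin{proof}
Use the notation of Proposition \ref{ideals}, and let $\fp:=\fp_L\cO(\fD)$. This is the prime ideal of a linear subspace through $\zeta_0$, and $\delta\notin\fp$. Put
\[\fc:=\{a\in\cA\mid\varphi(a)\in\fp\text{ for all }\varphi\in\cF\}.\]
This is an ideal of $\cA$, and $\delta$ is not a zero divisor on $\cA/\fc$. By Proposition \ref{three} (1) and (3), it contains $J$ and vanishes at $(x,\zeta_0)$.

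For each simple factor of $\fl$, put $J_i:=\bigcap_{\alpha\in S\cap\Phi_i^+}J_\alpha$ (an empty intersection being $\cA$), and
\[\fc_i:=\{a\in\cA\mid\delta^N\Delta_ia\in\fp^{k_i}J_i+J\}.\]
We claim that $\fc_i\subseteq\fc$. By Proposition \ref{three} (2), $\varphi(J_i)$ is divisible by $\prod_{\alpha\in S\cap\Phi_i^+}h_\alpha$. Let $a\in\fc_i$. If $\Phi_i^+\subseteq S$, we get $\delta^N\varphi(a)\in\fp^{k_i}$, so $\varphi(a)\in\fp$. Otherwise $k_i=2$ and $\Phi^+_i\setminus S$ is a single root $\alpha$, and we get $\delta^Nh_\alpha\varphi(a)\in\fp^2$. As $\delta^Nh_\alpha$ vanishes to order exactly one along $\fp$, again $\varphi(a)\in\fp$. This proves the claim.

Since $B$ is flat over $\cA/J$, extension of ideals to $B$ commutes with finite intersections and with colon ideals. Proposition \ref{ideals} (1) and Lemma \ref{ss} give $\delta^N\Delta_i\jj_iB\subseteq\fp^{k_i}J_iB$. Therefore $\jj_iB\subseteq\fc_iB\subseteq\fc B$. Clearly $\fp B\subseteq\fc B$, and $\delta$ is not a zero divisor on $B/\fc B$. Hence $\jj B\subseteq\fc B\subseteq\fm_B$. So $(\nu_x,0)$ lies in the zero set of $\jj$, and we conclude by Proposition \ref{ideals} (2).
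\end{proof}

\begin{theorem}\label{main}
Assume Hypothesis \ref{hyp}, and that $G$ is simply connected or $\kappa-\rho\in X^*(T)$. Let $w\in W^\kappa$, and suppose that $I_w$ kills a non-zero vector of $\Pi^{\an}[\fm_x]$. Then the semisimple part of $\Theta_x$ is conjugate to $\kappa$, and $\nu_x$ lies in every elementary orbit closure which contains $O(I_w)$. If $(*)$ holds, then $\nu_x\in\overline{O(I_w)}$.
\end{theorem}
\begin{proof}
The first assertion is \eqref{sen} for $z=w$. Given an elementary orbit whose closure contains $O(I_w)$, choose $z$ as in Lemma \ref{cell}. The vector is killed by $I_z\subseteq I_w$, so Proposition \ref{elem} applies. The last assertion follows from Proposition \ref{orbits}.
\end{proof}

\section{Applications}

\subsection{Growth of eigenvectors}

We deduce a lower bound for the Gelfand--Kirillov dimension. Let $d_x$ be the dimension of the space of horizontal sections of $D_x(\hg)[1/t]$. By \cite{Fo}, it is the sum over $\tau$ of the dimensions of the components of $D_{\rm dR}(\Ad\circ\, r_{\tau,x})$ at the embeddings $L_\tau\subset E$.

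\begin{corollary}\label{growth}
Assume Hypothesis \ref{hyp}, with $G$ simply connected and without factors of type $F_4$ or $E_8$. Let $0\neq v\in\Pi^{\an}[\fm_x]$ be finite under the centre of $U$. Then $2\GK Uv\geq\dim\fg-d_x$.
\end{corollary}
\begin{proof}
Among the annihilators of the non-zero submodules of $Uv\otimes_E\overline E$, choose a maximal one, $I$. It is prime and meets the centre in an ideal of finite codimension, so it is primitive (\cite[Kap.~7]{Ja}). After enlarging $E$, Theorem \ref{main} applies to $I$. The normal form shows that $d_x$ is the dimension of the centralizer of $\nu_x$ in $\fh$. So by \eqref{gk},
\[\dim\fg-d_x=|\Phi|-|\Phi_\kappa|+\dim H\nu_x\leq\GK U/I\leq\GK U/\Ann(Uv).\]
The last term is at most $2\GK Uv$ by the inequality of Gabber and Joseph (\cite[Thm.~9.11]{KL}).
\end{proof}

\subsection{Definite symplectic and orthogonal groups}\label{secglobal}

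We check Hypothesis \ref{hyp} in the setting of the introduction.

Let $p>2$ and let $\mathcal G/F$ be as there. Put $G:={\rm Res}_{F\otimes\Q_p/\Q_p}\mathcal G$. Put $N:=2n+1$ in the symplectic case and $N:=2n$ in the orthogonal case. By Ta\"\i bi's extension \cite{Ta} of Arthur's classification, on which this subsection relies, an automorphic representation of $\mathcal G$ has a self-dual Arthur parameter of dimension $N$. Applying \cite[Thm.~2.1.1]{BLGGT} to its constituents gives a representation $r:\Gal_F\to\GL_N(\overline E)$. It matches the Satake parameters and satisfies $r\cong r^\vee\otimes\chi_{\rm cyc}^{1-N}$. It is de Rham above $p$, with Hodge--Tate weights given, up to a common shift, by the infinitesimal character.

For a tame level $U^p$, consider the space of continuous functions $\mathcal G(F)\backslash\mathcal G(\mathbb A_F^\infty)/U^p\to E$ and its completed Hecke algebra of unramified operators. Let $\Pi$ and $\bT$ be their localizations at a maximal ideal whose residual representation $\overline r$ is absolutely irreducible.

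\begin{proof}[Proof of Theorem \ref{intA}]
For $K$ small, the double quotient is a finite union of free $K$-orbits. So $\Pi^0$ is a direct summand of a power of $\cC(K,\cO_E)$, and it is itself such a power because $\cO_E[[K]]$ is local. The locally algebraic vectors are classical automorphic forms, on which the Hecke algebra acts semisimply. They are dense in $\Pi$.

As $\overline r$ is absolutely irreducible, the representations above interpolate to $r:\Gal_F\to\GL_N(\bT)$, and $\bT$ is a quotient of a noetherian deformation ring (\cite{Ch}). By Carayol's lemma $r\cong r^\vee\otimes\chi_{\rm cyc}^{1-N}$. The resulting pairing is unique up to a scalar, so it is symmetric or alternating. It is symmetric if $N$ is odd, and alternating if $N$ is even by \cite{BCh} applied at a classical point. After enlarging $E$, $r$ thus takes values in the split group ${\rm GO}_{2n+1}(\bT)$ or ${\rm GSp}_{2n}(\bT)$.

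The simple factors of $\fg$ are indexed by the embeddings $\tau:F\hookrightarrow E$. Let $L_\tau$ be the closure of $\tau(F)$, and $r_\tau$ the projection of $r|_{\Gal_{L_\tau}}$ to the adjoint group. In types $B$ and $C$, the conjugacy class of a semisimple element of the Lie algebra is determined by its eigenvalues in the standard representation. So the Hodge--Tate cocharacters are as required, and Hypothesis \ref{hyp} holds. We conclude by Theorem \ref{main}, as $(*)$ is automatic.
\end{proof}

\appendix
\section{Appendix}

\subsection{Closed spans of matrix coefficients}

We prove the density statement used in \S~\ref{secfun}. It is akin to Stanciu's results on ideals of affinoid enveloping algebras (\cite{St}). Allowing a loss of radius gives a short proof, valid for all $p$.

Through symmetrization, we view power series on $\fg$ as linear forms on $U$. This identification is equivariant for the adjoint action of $G$.

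\begin{proposition}\label{closure}
There is $C\geq1$, depending only on $G$ and the norm on $\fg$, with the following property. Let $N$ be a highest weight module whose matrix coefficients converge on $\mathbb B(R)$, and let $f\in\cO(\mathbb B(R))$ vanish on $\Ann N$. Then for $R'\leq R/C$, the series $f$ lies in the closed span of these matrix coefficients in $\cO(\mathbb B(R'))$.
\end{proposition}
\begin{proof}
Step 1. Let $\cH:E[G]\to E$ be the invariant linear form with $\cH(1)=1$. Embed the split $\Z$-form $G_\Z$ of $G_E$ as a closed subgroup of some ${\rm SL}_s$. We claim that $|\cH(q)|\leq C_0^d$ for every monomial $q$ of degree $d$ in the matrix entries, with $C_0$ independent of $q$.

We may replace $q$ by its component of weight zero for right translation, which is still in $\Z[G_\Z]$. The projection onto invariants is then given by the extremal projector (\cite{AST}). On vectors of weight zero this is the product, in a convex order on $\Phi^+$, of the operators
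\[\sum_{j\geq0}(-1)^j\binom{j+\langle\rho,\alpha^\vee\rangle}{j}^{-1}\frac{f_\alpha^j}{j!}\,\frac{e_\alpha^j}{j!}.\]
Divided powers preserve $\Z[G_\Z]$ and the degree, and only the terms with $j=O(d)$ contribute. The binomial coefficients are then positive integers of size $2^{O(d)}$. The claim follows.

So $\cH$ extends continuously to $\cO(\bG_0)$, where $\bG_0$ is the intersection of $G_E^{\an}$ with a large closed ball of matrices. Let $\bG\supseteq\bG_0$ be a connected affinoid subdomain of $G_E^{\an}$, and let $C$ bound the norm of $\Ad$ on $\bG$.

Step 2. Let $\mathfrak a$ be the set of $\psi\in\cO(\bG)$ with $\cH(q\psi)=0$ for all $q\in E[G]$. As $E[G]$ is dense in $\cO(\bG_0)$, this is an ideal. It is stable under invariant vector fields and does not contain $1$. Since $\bG$ is smooth and connected, $\mathfrak a=0$.

Step 3. Let $\mathcal M$ be the span of the matrix coefficients. By the Hahn--Banach theorem, it is enough to show that a continuous linear form $u$ on $\cO(\mathbb B(R'))$ which kills $\mathcal M$ also kills $f$. For $f'\in\cO(\mathbb B(R))$, put $\psi_{f'}(g):=u(f'\circ\Ad g)$. This defines $\psi_{f'}\in\cO(\bG)$. If $c\in\mathcal M$, all derivatives of $\psi_c$ at $1$ vanish, because $\mathcal M$ is stable under $\ad\fg$. So $\psi_c=0$.

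Let $q\in E[G]$. Computing degree by degree, we see that $\cH(q\psi_{f'})$ only depends on the restriction of $f'$ to a sum $U'$ of finitely many isotypic components of $U$. As $N$ has an infinitesimal character, the image of $U'$ in $U/\Ann N$ is finite dimensional by Kostant's theorem. The space $\mathcal M$ separates its points. So some $c\in\mathcal M$ agrees with $f$ on $U'$, and $\cH(q\psi_f)=\cH(q\psi_c)=0$. By Step 2, $\psi_f=0$. Evaluating at $1$ gives $u(f)=0$.
\end{proof}

\subsection{Special orbits as intersections}\label{apporb}

We prove the statement on orbit closures used in Theorem \ref{main}. In the classical types, the relation between special orbits and intersections of Richardson closures goes back to Kempken (\cite{Ke}) and Spaltenstein (\cite{Sp2}); we include an argument.

\begin{proposition}\label{orbits}
Let $\fh$ be simple and not of type $E_8$. Let $O$ be a special orbit, other than $\widetilde A_1$ in type $F_4$. Then $\overline O$ is an intersection of closures of elementary orbits. Consequently the same holds for any reductive $\fh$ and any special orbit satisfying $(*)$.
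\end{proposition}
\begin{proof}
The last assertion follows from the first by taking the regular orbit in all factors but one.

Let $d$ be the duality between nilpotent orbits of $\fh$ and of its Langlands dual (\cite[Ch.~III]{Sp1}, \cite[Appendix]{BV}). It reverses the closure order. It satisfies $d^2(O')\geq O'$, with equality for special $O'$. If $\xi$ is the saturation of an orbit $\xi_L$ of a Levi subalgebra, then $d(\xi)$ is induced from $d(\xi_L)$. Hence $d(\xi)$ is elementary if $\xi_L$ is regular, or if it is subregular in one simply laced factor and regular in the others.

{\bf Classical types.} In type $A$ every orbit is Richardson. In types $B$, $C$, $D$, let $O'\not\leq O$, and put $a:=d(O)$ and $b:=d(O')$. Then $a\not\leq b$, since otherwise $O'\leq d^2(O')\leq d^2(O)=O$. It suffices to find $\xi$, regular in a Levi subalgebra, with $\xi\leq a$ and $\xi\not\leq b$. Indeed, then $O\leq d(\xi)$, whereas $O'\leq d(\xi)$ would give $\xi\leq d^2(\xi)\leq b$.

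If $a$ and $b$ have the same partition, it is very even and we take $\xi=a$. Otherwise there is $j$ with $s:=a_1+\dots+a_j>b_1+\dots+b_j$, and by convexity we may assume $a_j>a_{j+1}$. Let $\xi$ consist of $j$ parts, as equal as possible and of sum $s$, followed by ones. Then $\xi\leq a$ and $\xi\not\leq b$; if $\xi=a$ is very even, we give it the label of $a$.

If $a$ is symplectic, $s$ is even. So the parts of $\xi$ form equal pairs, apart from at most one even part. If $a$ is orthogonal, $s\equiv j\bmod2$. So the parts of $\xi$ form equal pairs, apart from one odd part in type $B$, and apart from either nothing or an odd part and a $1$ in type $D$. These are the partitions of orbits which are regular in a Levi subalgebra.

{\bf Exceptional types.} We use the tables of \cite[\S~13.1, \S~13.4]{Ca}, and the fact that even orbits are Richardson.

In type $G_2$ all special orbits are even. In type $F_4$ the special orbits other than $\widetilde A_1$ and $A_1+\widetilde A_1$ are Richardson, and $\overline{A_1+\widetilde A_1}$ is the intersection of the closures of the even orbits $A_2$ and $\widetilde A_2$.

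In types $E_6$ and $E_7$, write $O=d(\xi)$ with $\xi$ special. By the remark on $d$ above, $O$ is elementary unless the Bala--Carter label of $\xi$ is $E_6(a_3)$ or $E_7(a_i)$ with $2\leq i\leq5$. The dual of $E_6(a_3)$ in $E_6$ is the even orbit $A_2$, so its dual in $E_7$ is Richardson as well. The duals of $E_7(a_3)$ and $E_7(a_5)$ are the even orbits $A_2$ and $D_4(a_1)$. The duals of $E_7(a_2)$ and $E_7(a_4)$ are $2A_1$ and $A_2+2A_1$, and in $E_7$
\[\overline{2A_1}=\overline{(3A_1)''}\cap\overline{A_2},\qquad\overline{A_2+2A_1}=\overline{2A_2}\cap\overline{A_2+3A_1}.\]
The four orbits on the right hand sides are even.
\end{proof}

\end{document}
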